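\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\declaretheorem[numberwithin=section,name=Theorem]{thm}
\declaretheorem[name=Theorem,numbered=no]{thm*}
\declaretheorem[name=Corollary,sibling=thm]{cor}
\declaretheorem[name=Lemma,sibling=thm]{lem}
\declaretheorem[name=Proposition,sibling=thm]{prop}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sF}{\mathsf{F}}

\begin{document}
\title[Splittings over Coarse $PD_n$ Spaces and the Kropholler Conjecture]{Group Splittings, Coarse Poincar\'e Duality Spaces and the Kropholler Conjecture}
\author{Claude}
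\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated group and $W\subseteq G$ a coarse $PD_n^{\Z_2}$ subspace. We prove that if $W$ has three essential, coarse disjoint, coarse complementary components, then $G$ splits over a subgroup at finite Hausdorff distance from $W$. If $W$ has two, then either $G$ splits or the coarse homology of $G$ in dimension $n+1$ has a non-zero invariant functional. This strengthens a theorem of Margolis. Both results rest on the Kropholler conjecture, which we prove for all finitely generated groups.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem in geometric group theory is to decide which decompositions of a group are visible in its large-scale geometry. A group \emph{splits} over $H$ if it is a non-trivial amalgam $A*_HB$ or an HNN extension $A*_H$. By Stallings' theorem \cite{Sta}, splittings over finite subgroups are detected by the number of ends. Papasoglu found the analogue one dimension up.

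\begin{thm*}[\cite{Pap}]
A finitely presented one-ended group that is not virtually a surface group splits over a two-ended subgroup exactly when some coarsely embedded line coarsely separates it.
\end{thm*}

In higher dimensions the line is replaced by a \emph{coarse $PD_n$ space} in the sense of Kapovich and Kleiner \cite{KK}, such as the universal cover of a closed aspherical $n$-manifold. Throughout, $n\geq1$, and homology, finiteness properties and Poincar\'e duality are taken over $\Z_2$. A \emph{coarse complementary component} of $W\subseteq G$ is a subset whose boundary stays within bounded distance of $W$. It is \emph{essential} if the fundamental class of $W$ bounds in it, as $\mathbb{R}^n$ bounds a half-space. The main theorem of Margolis' paper \cite{Mar18} is the following.

\begin{thm*}[\cite{Mar18}]
Suppose $G$ is of type $FP_{n+1}$ and a coarse $PD_n$ subspace $W\subseteq G$ has three essential, coarse disjoint, coarse complementary components. Then $G$ splits over a subgroup that lies in a bounded neighbourhood of $W$.
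\end{thm*}

Margolis shows that $W$ is at finite Hausdorff distance from a subgroup, and obtains the splitting from Dunwoody's proof \cite{Dun17} of the Kropholler conjecture. A gap in that proof is reported in \cite{HT}, and Dunwoody has since described both it and a second attempt as incorrect \cite{Dun22}. The splitting is therefore conditional on the conjecture, except under additional hypotheses such as those in \cite[\S6.3]{Mar18}.

Our main theorem is unconditional and goes further in three ways. It assumes only finite generation, it identifies the edge group up to commensurability, and it treats two components as well as three. We write $HX_*$ for coarse homology.

\begin{restatable*}{thm}{mainthm}\label{thm:main}
Let $G$ be a finitely generated group and $W\subseteq G$ a coarse $PD_n$ subspace.
\begin{enumerate}
\item If $W$ has three essential, coarse disjoint, coarse complementary components, then $G$ splits over a subgroup at finite Hausdorff distance from $W$.
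\item If $W$ has two, then either $G$ splits or there is a non-zero $G$-invariant linear map $HX_{n+1}(G)\to\Z_2$.
\end{enumerate}
\end{restatable*}

When $G$ is of type $FP_{n+1}$, the second alternative in (2) comes from a non-zero invariant class in $H^{n+1}(G,\Z_2G)$, so $G$ is a \emph{coarse $(n+1)$-manifold group} in the sense of \cite{Mar18}. These groups play the role that virtually surface groups play in Papasoglu's theorem. With two components, \cite{Mar18} obtains a codimension one subgroup instead of a splitting, and assumes that $W$ is the image of a subgroup under a quasi-isometry.

The algebraic input is the Kropholler conjecture itself, which dates from 1988.

\begin{restatable*}{thm}{kropthm}\label{thm:krop}
Let $G$ be a finitely generated group and $H\leq G$ any subgroup. If there is a proper $H$-almost invariant set $C$ with $CH=C$, then $G$ splits over a subgroup commensurable with a subgroup of $H$. The splitting can be chosen so that $H$ is elliptic.
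\end{restatable*}

Special cases were proved by Kropholler \cite{Kro}, Dunwoody--Roller \cite{DR}, Niblo \cite{Nib} and Kar--Niblo \cite{KN}. More recently, Hagen--Touikan \cite{HT} treated cocompact cubulations and Petrosyan \cite{Pet} treated subgroups of finite splitting height. Kropholler observed that if two translates of $C$ cross, one of their corners is almost invariant over an intersection of conjugates of $H$. The obstacle to an induction is that such intersections may descend for ever. We avoid measuring the subgroups. Instead we compactify the coboundary of $C$, show that the result has finite Cantor--Bendixson rank, and induct on the rank and the number of points of top rank. This proves a stronger statement, Theorem~\ref{thm:resolve}, which also controls the vertex groups and is what identifies the edge group in Theorem~\ref{thm:main}.

We give two applications. A group of type $FP_{n+1}$ is \emph{$(n-1)$-acyclic at infinity} if $H^k(G,\Z_2G)=0$ for $k\leq n$; for $n=1$ this means one-ended. In such groups, essential components come for free.

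\begin{restatable*}{thm}{acycthm}\label{thm:acyc}
Let $G$ be of type $FP_{n+1}$ and $(n-1)$-acyclic at infinity, and suppose that a coarse $PD_n$ subspace $W$ coarsely separates $G$. Then $G$ splits or is a coarse $PD_{n+1}$ group. If $W$ coarsely $3$-separates $G$, then $G$ splits over a subgroup at finite Hausdorff distance from $W$.
\end{restatable*}

The hypotheses of Theorems~\ref{thm:main} and~\ref{thm:acyc} are preserved by quasi-isometries. The counterpart of Theorem~\ref{thm:acyc} in \cite{Mar18} needs three components, and needs $W$ to come from a subgroup none of whose infinite index subgroups coarsely separates. The second application also sharpens a result of \cite{Mar18}. Here $\mathrm{Comm}$ denotes the commensurator.

\begin{restatable*}{cor}{commcor}\label{cor:comm}
Let a finitely generated group $G$ act on a tree, and let $e$ be an edge with endpoints $v,w$ whose stabiliser $H$ is a coarse $PD_n$ group. Suppose $|\mathrm{Comm}_{G_v}(H):H|\geq2$ and $|\mathrm{Comm}_{G_w}(H):H|\geq3$. If $\phi:G\to G'$ is a quasi-isometry, then $G'$ splits over a subgroup at finite Hausdorff distance from $\phi(H)$.
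\end{restatable*}

The examples in Section~\ref{sec:examples} show that the obvious further strengthenings of Theorem~\ref{thm:main} are false. In particular, `essential' cannot be weakened to `deep'. With two components one cannot require a coarse $PD_n$ edge group, even in Theorem~\ref{thm:acyc}: the literal analogue of Papasoglu's theorem fails for $n=3$.

Our passage from $W$ to a subgroup adapts the non-crossing lemma of Margolis and the mobility sets of Kleiner, both presented in \cite{Mar18}. Sections~\ref{sec:prelim} and~\ref{sec:pd} contain preliminaries. Section~\ref{sec:cuts} proves Theorem~\ref{thm:krop} and uses no homology. Section~\ref{sec:split} proves the remaining results.

\section{Coarse Geometric Preliminaries}\label{sec:prelim}

From now on $G$ is a group with a finite symmetric generating set $S$ and the associated word metric. Its Cayley graph $\Gamma$ has directed edges $(g,gs)$. We write $X^*$ for the complement of a set $X$, $G_X$ for its stabiliser and $N_r(X)$ for its closed $r$-neighbourhood. An edge \emph{leaves} $X$ if it goes from $X$ to $X^*$.

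\subsection{Coarse Complementary Components}
A set is \emph{near} $W\subseteq G$ if it lies in some $N_R(W)$. A set $C$ is a \emph{coarse complementary component} of $W$ if the set of endpoints of edges leaving $C$ is near $W$. It is \emph{deep} if it is not near $W$. Components are \emph{coarse disjoint} if their pairwise intersections are near $W$. We say $W$ \emph{coarsely $k$-separates} $G$ if it has $k$ deep, coarse disjoint, coarse complementary components, and omit $k$ when $k=2$.

A set is near a subgroup $H$ exactly when it lies in finitely many cosets $Hg$. Thus a subgroup is near $H$ exactly when it is \emph{virtually contained} in $H$, that is, has a finite index subgroup in $H$.

\begin{lem}\label{lem:basic}
Let $C$ be a coarse complementary component of $W$, and let $H,K\leq G$.
\begin{enumerate}
\item For each $r$, the set $N_r(C)\cap N_r(C^*)$ is near $W$.
\item If $C$ is deep and $H$ has infinite index, then $C$ is not near $H$.
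\item A set that is near both $H$ and $K$ is near $H\cap K$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) holds because every path from $C$ to $C^*$ contains an edge leaving $C$. By (1), a deep component contains arbitrarily large balls. If these were centred in $N_R(H)$, then $C$ would contain arbitrarily large balls centred in $H$. Such balls have points arbitrarily far from $H$, since $H\backslash\Gamma$ is infinite. This proves (2). For (3), note that $Hx\cap Ky$ is empty or a coset of $H\cap K$.
\end{proof}

\subsection{Almost Invariant Sets}
A set $C$ is \emph{$H$-almost invariant} if $C\triangle Cg$ is near $H$ for each $g\in G$, or equivalently if $C$ is a coarse complementary component of $H$. It is \emph{proper} if $C$ and $C^*$ are both deep.

A family of left cosets of $H$ is \emph{uniformly one-sided} for $C$ if, for some $R$, each of them lies in $C\cup N_R(H)$ or in $C^*\cup N_R(H)$. As the cosets are disjoint, we can then change $C$ inside $N_R(H)$ so that each of them lies in $C$ or in $C^*$. We call this \emph{straightening} $C$. If the family consists of all left cosets, the result satisfies $CH=C$.

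The \emph{atoms} of $C$ are the maximal subsets of $G$ that are not separated by any $hC$ with $h\in H$. They partition $G$ and are permuted by $H$.

\begin{lem}\label{lem:atoms}
Let $C$ be a proper $H$-almost invariant set.
\begin{enumerate}
\item Each atom $Y$ is almost invariant over $H_Y=H\cap G_Y$, and $H_Y$ has finite index in $G_Y$. Each edge of $\Gamma$ leaves only finitely many of the sets $gY$.
\item Some atom contained in $C$ is not near $H$.
\end{enumerate}
\end{lem}
\begin{proof}
The edges that leave some atom are near $H$, so they form finitely many $H$-orbits. If two edges leaving $Y$ lie in the same $H$-orbit, they lie in the same $H_Y$-orbit. Hence the edges leaving $Y$ form a non-empty finite union of $H_Y$-orbits. Since $G$ acts freely on directed edges, (1) follows. There are also only finitely many $H$-orbits of atoms, so the union of all the atoms that are near $H$ is itself near $H$. This gives (2).
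\end{proof}

\section{Coarse Homology and Poincar\'e Duality}\label{sec:pd}

A \emph{$k$-simplex} of $X\subseteq G$ is a $(k+1)$-tuple of points of $X$. Finite sums of simplices over $\Z_2$ form the usual complex $\Delta_\bullet(X)$. A \emph{chain of scale $r$} is a possibly infinite sum of simplices of diameter at most $r$, and its \emph{support} is the set of their vertices. A \emph{chain} always means a chain of some finite scale. The homology of the complex of chains is the \emph{coarse homology} $HX_*(X)$ \cite{Roe}. Close maps are chain homotopic by the prism operator, so $HX_*$ is invariant under coarse isometries. In particular, chains near $W$ also compute $HX_*(W)$.

We recall the definition of a coarse $PD_n$ space $W$ from \cite{KK,Mar18}. It carries a chain complex $\sC_\bullet$ in which each $\sC_k$ has a basis whose elements are placed at points of $W$. There are boundedly many at each point, and at least one when $k=0$. The boundary map has \emph{finite displacement}: in each dimension, it moves supports a bounded distance. The complex is augmented by sending each basis element of $\sC_0$ to $1$, and is \emph{uniformly acyclic}: a reduced $k$-cycle in an $r$-ball bounds in a concentric ball whose radius depends only on $k$ and $r$. Finally, writing $\sC_c^\bullet$ for finitely supported cochains, there are chain maps
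\[P:\sC_c^{n-\bullet}\to\sC_\bullet\qquad\text{and}\qquad\bar P:\sC_\bullet\to\sC_c^{n-\bullet}\]
of finite displacement that are homotopy inverse by homotopies of finite displacement. The property is invariant under coarse isometries. We mostly use it through the next lemma.

\begin{lem}\label{lem:degree}
Let $W\subseteq G$ be a coarse $PD_n$ space. Then $HX_n(W)\cong\Z_2$, so each $n$-cycle $y$ near $W$ has a degree $\deg y\in\Z_2$. For each $r$ there is an $r'$ such that the following hold for $n$-cycles $y$ of scale $r$ supported in $N_r(W)$.
\begin{enumerate}
\item For each $x\in W$ there is a set $\omega_x$ of simplices in $N_{r'}(x)$, independent of $y$, such that $\deg y$ is the parity of the number of simplices of $y$ in $\omega_x$.
\item If $\deg y=0$, then $y$ bounds a chain of scale $r'$ supported in $N_{r'}(\operatorname{supp}y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Call a map \emph{controlled} if its displacement on a simplex or basis element is bounded in terms of dimension and diameter. By induction on dimension, uniform acyclicity and coning give controlled augmentation preserving chain maps $f:\Delta_\bullet(W)\to\sC_\bullet$ and $f':\sC_\bullet\to\Delta_\bullet(W)$, and controlled homotopies from $ff'$ and $f'f$ to the identities. Extend $f$ to $\Delta_\bullet(G)$ by precomposing with a closest point projection $G\to W$. On each $N_r(W)$, the map $f$ is still controlled and $f'f$ is still controlled homotopic to the identity.

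Controlled maps extend to infinite chains. So $HX_*(W)$ is the homology of the complex of infinite chains in $\sC_\bullet$, which is the linear dual of $\sC_c^\bullet$. Now $H^n(\sC_c^\bullet)\cong H_0(\sC_\bullet)=\Z_2$ is generated by $\bar Pb$, for any basis element $b\in\sC_0$. Hence $HX_n(W)\cong\Z_2$ and
\begin{equation}\label{eq:deg}
\deg y=(\bar Pb)(fy).
\end{equation}
Taking $b$ at $x$ gives (1). If $\deg y=0$, then $fy$ is a boundary. As $\bar P$ vanishes in dimension $n+1$, we get $\bar Pfy=0$. A controlled homotopy from $f'P\bar Pf$ to the identity, applied to $y$, now gives (2).
\end{proof}

The following is a form of the packing principle of \cite{KK}.

\begin{cor}\label{cor:packing}
If $X$ is near a coarse $PD_n$ subspace $W$ and $HX_n(X)\neq0$, then $W$ is near $X$.
\end{cor}
\begin{proof}
Let $y$ be an $n$-cycle in $X$ that does not bound near $X$. By Lemma~\ref{lem:degree}(2) it has degree one, so by Lemma~\ref{lem:degree}(1) it passes uniformly close to every point of $W$.
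\end{proof}

\section{Cuts, Trees and the Kropholler Conjecture}\label{sec:cuts}

Actions on trees are without inversions. A subgroup is \emph{elliptic} if it fixes a vertex, which happens as soon as it has a finite orbit. We refer to \cite{DD,GL} for standard facts about actions on trees.

\subsection{Cut Systems}
For a group $L$, an \emph{$L$-graph} will mean a connected graph on which $L$ acts with finitely many orbits of edges. It need not be locally finite. If $U$ is its vertex set, we regard its edge set as a symmetric subset $E\subseteq U\times U$, and put $\delta Z=E\cap(Z\times Z^*)$ for $Z\subseteq U$.

\begin{defn}
A non-empty proper subset $Z\subseteq U$ is a \emph{cut} if:
\begin{enumerate}
\item[(C1)] any two vertices are separated by only finitely many of the sets $lZ$, $l\in L$;
\item[(C2)] $L_Z$ has a finite orbit in $U$.
\end{enumerate}
A \emph{cut system} $\Omega$ is a finite union of orbits of cuts that is closed under complements. It defines an invariant pseudometric $d_\Omega(x,y)=|\{Z\in\Omega: x\in Z,\ y\notin Z\}|$. For a cut $Y$, we write $\Omega_Y$ for the system of translates of $Y$ and $Y^*$, and $d_Y$ for its pseudometric.
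\end{defn}

It suffices to check (C1) for adjacent vertices. By (C1), $\delta Z$ is a finite union of $L_Z$-orbits. By (C2), the orbits of $L_Z$ are bounded for every invariant pseudometric on $U$. Hence so is the set of endpoints of $\delta Z$.

The \emph{corners} of $Z$ and $Z'$ are the four intersections of $Z$ or $Z^*$ with $Z'$ or $Z'^*$. We say $Z$ and $Z'$ \emph{cross} if all four are non-empty.

\begin{lem}\label{lem:orbits}
A cut system has only finitely many $L$-orbits of crossing pairs.
\end{lem}
\begin{proof}
Given $Z\in\Omega$, take a finite connected subgraph that contains a finite $L_Z$-orbit and an edge from each $L_Z$-orbit in $\delta Z$. The union $\Lambda_Z$ of its $L_Z$-translates is connected and contains $\delta Z$. Make these choices equivariantly. By (C1), there are finitely many orbits of pairs $(Z,Z')$ such that $Z'$ separates $\Lambda_Z$ or $Z$ separates $\Lambda_{Z'}$. For any other pair, intersect the side of $Z'$ that misses $\Lambda_Z$ with the side of $Z$ that misses $\Lambda_{Z'}$. No edge leaves this corner, so it is empty.
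\end{proof}

The next lemma is a standard use of circumcentres.

\begin{lem}\label{lem:bounded}
Let $Y$ be a cut and suppose $M\leq L$ has $d_Y$-bounded orbits. Then there is $Y'\in\{Y,Y^*\}$ such that, for each vertex $x$, the set $\{m\in M:mx\in Y'\}$ is a finite union of right cosets of $M\cap L_Y$.
\end{lem}
\begin{proof}
We may assume the orbit $\mathcal O=\{mY:m\in M\}$ is infinite. Let $\varphi_x:\mathcal O\to\{0,1\}$ record which members contain $x$. The group $M$ acts isometrically on the affine Hilbert space $\varphi_x+\ell^2(\mathcal O)$, which does not depend on $x$. Orbits are bounded, so there is a fixed point, and this is a constant function. Hence either every $\varphi_x$ has finite support or every $1-\varphi_x$ does. Take $Y'=Y$ or $Y'=Y^*$ accordingly.
\end{proof}

\subsection{Systems with Few Deep Crossings}
Here we build a tree when the crossings that matter are finite in number. We use Sageev's construction \cite{Sag} with a variant of the almost inclusion order of Scott and Swarup \cite{SS}; compare \cite{NSSS}.

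We need three facts about a connected graph $X$, not necessarily locally finite, on which $L$ acts. A set of vertices with finite coboundary is \emph{tight} if it and its complement span non-empty connected subgraphs. A family of sets is \emph{nested} if no two members cross.
\begin{itemize}
\item The Boolean ring of sets with finite coboundary is generated by an $L$-invariant nested family of tight sets \cite[Theorem II.2.20]{DD}.
\item For each $m$, an edge lies in the coboundary of only finitely many tight sets whose coboundary has at most $m$ edges \cite[Proposition 4.1]{TW}.
\item Let $\mathcal E$ be an invariant nested family of non-empty proper sets, closed under complements, such that any two vertices are separated by finitely many members. Then $\mathcal E$ is the directed edge set of a tree $\T$ on which $L$ acts, possibly with inversions. There is an equivariant map $\nu:VX\to V\T$ such that $d(\nu x,\nu y)$ counts the members containing $x$ but not $y$ \cite[\S II.1]{DD}.
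\end{itemize}

Two members of a cut system $\Omega$ \emph{cross deeply} if all four corners are $d_\Omega$-unbounded.

\begin{prop}\label{prop:finite}
Let $\Omega$ be a cut system in an $L$-graph with vertex set $U$. Suppose that each member crosses only finitely many others deeply. Then $L$ acts on a tree so that:
\begin{enumerate}
\item $L_x$ is elliptic for each $x\in U$;
\item each edge stabiliser is commensurable with $L_Z$ for some $Z\in\Omega$;
\item each vertex stabiliser has $d_\Omega$-bounded orbits in $U$.
\end{enumerate}
\end{prop}
\begin{proof}
Distances refer to $d=d_\Omega$. If $U$ is bounded, a one-point tree will do, so assume it is not. Let $\Omega_0$ consist of those $Z\in\Omega$ for which both $Z$ and $Z^*$ are unbounded. The bounded members of $\Omega$ have uniformly bounded diameter. Those containing a vertex $x$ therefore all separate $x$ from a fixed distant vertex, so their number $b(x)$ is finite. Thus
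\begin{equation}\label{eq:d0}
d(x,lx)\leq d_{\Omega_0}(x,lx)+2b(x)\qquad(l\in L).
\end{equation}

\emph{Step 1: an order.} For $Z,Z'\in\Omega_0$, write $Z\leq Z'$ if either $Z\subseteq Z'$, or $Z\setminus Z'$ is bounded and $Z'\setminus Z$ is unbounded. This is a partial order, since it is the union of inclusion with strict inclusion modulo bounded sets. Complementation reverses it, and $Z$ is incomparable with $Z^*$. Call $Z'$ \emph{transverse} to $Z$ if it is comparable with neither $Z$ nor $Z^*$.

We claim that only finitely many $Z'$ are transverse to a given $Z$. By hypothesis, we need only consider those for which some corner is bounded. Passing to complements, suppose this corner is $Z\setminus Z'$. Transversality then forces $Z\setminus Z'$ and $Z'\setminus Z$ to be bounded and non-empty, so $Z$ and $Z'$ cross. By Lemma~\ref{lem:orbits}, such $Z'$ form finitely many $L_Z$-orbits. By (C2), all the sets $Z\triangle Z'$ therefore lie in one bounded set. Choose $p\in Z$ and $q\in Z^*$ outside it. Each $Z'$ separates $p$ from $q$, and (C1) proves the claim.

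\emph{Step 2: orientations.} An \emph{orientation} is a subset of $\Omega_0$ containing exactly one member of each pair $\{Z,Z^*\}$. A \emph{conflict} in it is a pair of members with $Z\leq Z'^*$. We claim that the orientation $\sigma_x=\{Z\in\Omega_0:x\in Z\}$ has finitely many conflicts.

In such a conflict, $Z\cap Z'$ contains $x$. So this corner is bounded and the other three are unbounded. By Lemma~\ref{lem:orbits}, its diameter is at most a constant $\rho$. Fix $y$ with $d(x,y)>\rho$. One of $Z,Z'$, say $Z$, separates $x$ from $y$, which leaves finitely many choices for $Z$. For each of them fix $y'\in Z$ with $d(x,y')>\rho$. Then $Z'$ separates $x$ from $y'$, which leaves finitely many choices for $Z'$. This proves the claim.

Delete from $\sigma_x$ the finitely many members involved in conflicts, and orient the missing pairs one at a time. This can be done without creating a conflict. Indeed, if neither $Z$ nor $Z^*$ could be added, there would be earlier choices with $Z_1\leq Z^*$ and $Z_2\leq Z$, and then $Z_1\leq Z_2^*$. We obtain a conflict-free orientation $\tau_x$. It agrees with $\sigma_x$ outside a finite $L_x$-invariant set, so its $L_x$-orbit is finite.

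\emph{Step 3: a graph.} The vertices of $X$ are the conflict-free orientations that differ from some, hence every, $\sigma_x$ on finitely many pairs. Two are adjacent if they differ on one pair. Given distinct vertices $\tau,\tau'$, let $Z$ be minimal in $\tau\setminus\tau'$. Replacing $Z$ by $Z^*$ in $\tau$ creates no conflict, because any $Z_1\in\tau$ with $Z_1<Z$ would lie in $\tau'$ and conflict there with $Z^*$. So $X$ is connected and $d_X(\tau,\tau')=|\tau\setminus\tau'|$. By \eqref{eq:d0}, a subgroup with bounded orbits in $X$ has bounded orbits in $U$.

Put $X_Z=\{\tau:Z\in\tau\}$. At an edge leaving $X_Z$, no $Z'$ with $Z'<Z$ or $Z'<Z^*$ can be chosen. Hence such an edge is determined by its choices on the cuts transverse to $Z$, and $\delta X_Z$ is finite by Step 1. The stabiliser of any edge in $\delta X_Z$ is therefore a finite index subgroup of $L_Z$.

\emph{Step 4: the tree.} Take a nested generating family of tight sets in $X$. Being nested, it spans the Boolean ring additively, modulo the constant $VX$. For each of finitely many orbit representatives $Z\in\Omega_0$, write $X_Z=\sum_{D\in\mathcal E_Z}D$ modulo $VX$, with $\mathcal E_Z$ as small as possible.

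Each $D\in\mathcal E_Z$ is linked to $X_Z$ by a sequence in $\mathcal E_Z\cup\{X_Z\}$ whose consecutive coboundaries share an undirected edge. Otherwise the coboundaries of the unlinked terms would sum to zero, and these terms could be dropped. By the second fact above, the stabiliser of a tight set is commensurable with that of any edge in its coboundary. Hence $L_D$ is commensurable with $L_Z$.

Let $\mathcal E$ consist of the translates of all these $D$ and their complements. By the second fact, the third applies to $\mathcal E$. Let $\T$ be the resulting tree, subdivided to remove inversions. Then (2) holds, and (1) holds because $L_x$ has a finite orbit in $X$. If $lX_Z$ separates $\tau$ from $\tau'$, then so does $lD$ for some $D\in\mathcal E_Z$, and $lD$ determines $lZ$ up to $|L_D:L_D\cap L_Z|$ possibilities. So $d_X(\tau,\tau')$ is at most a constant times $d(\nu\tau,\nu\tau')$. Vertex stabilisers of $\T$ thus have bounded orbits in $X$, which gives (3).
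\end{proof}

\subsection{The Complexity of a Cut}\label{sec:complexity}
Let $H\leq G$. We work in the $G$-graph with vertex set $V=G/H$, base vertex $o=H$ and edge set $E=\{(go,gso):g\in G,\ s\in S\}$. Here (C2) says that the stabiliser of a cut is virtually contained in a conjugate of $H$.

Fix a cut $A$, and let $\mathcal B$ be the Boolean algebra of subsets of $V$ generated by $\Omega_A$. Map $V$ to the compact space $\{0,1\}^{\Omega_A}$ by recording which cuts contain each vertex, and let $\hat V$ be the closure of the image. For $Y\in\mathcal B$, the closure $\hat Y$ of the image of $Y$ is clopen in $\hat V$, and $Y\mapsto\hat Y$ preserves Boolean operations. We say that $Y$ separates points of $\hat V$ when $\hat Y$ does.

Let $\hat E$ be the closure of the image of $E$ in $\hat V\times\hat V$, with the diagonal removed. For $Y\in\mathcal B$, the set
\[\hat\delta Y=\hat E\cap(\hat Y\times\hat Y^*)\]
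is compact and open in $\hat E$, and is the closure of the image of $\delta Y$. Put $\hat E^{(0)}=\hat E$, and let $\hat E^{(k+1)}$ be the set of non-isolated points of $\hat E^{(k)}$. These sets are closed in $\hat E$, and invariant under $G$ and under reversal of edges.

\begin{lem}\label{lem:rank}
\begin{enumerate}
\item $\hat E^{(k)}$ is empty for large $k$.
\item Let $Y\in\mathcal B$ be a cut, $x\in V$, and $p$ an endpoint of an element of $\hat E$. Then only finitely many members of $\Omega_Y$ separate $x$ from $p$.
\end{enumerate}
\end{lem}
\begin{proof}
The open sets $\hat\delta Z$, $Z\in\Omega_A$, cover $\hat E$. The endpoints of $\delta Z$ form a $d_A$-bounded set, whose diameter does not depend on $Z$. So for some fixed $R$, the image of $\delta Z$ lies in a set $B_R$ consisting of all points of $\{0,1\}^{\Omega_A}\times\{0,1\}^{\Omega_A}$ that differ from a given point in at most $R$ coordinates. The set $B_R$ is closed, and each point of $B_R\setminus B_{R-1}$ is isolated in $B_R$. By induction $\hat\delta Z\cap\hat E^{(k)}\subseteq B_{R-k}$, so $\hat E^{(R+1)}=\emptyset$. This proves (1).

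The point $p$ is a limit of endpoints of $\delta Z$ for a single $Z\in\Omega_A$. These endpoints form a $d_Y$-bounded set. Any finitely many members of $\Omega_Y$ that separate $x$ from $p$ also separate $x$ from a neighbourhood of $p$, and so from one of these endpoints. This bounds their number and proves (2).
\end{proof}

\begin{defn}
Let $Y\in\mathcal B$ be a cut, and let $k$ be the largest integer such that $\hat\delta Y\cap\hat E^{(k)}\neq\emptyset$. This intersection is compact and discrete, so it has a finite number $m$ of elements. We call them the \emph{top edges} of $Y$, and their endpoints the \emph{anchors} of $Y$. The \emph{complexity} of $Y$ is $c(Y)=(k,m)$.
\end{defn}

Complexities are well-ordered lexicographically. All members of $\Omega_Y$ have the same complexity. Anchors are equivariant, and a cut has the same anchors as its complement. By Lemma~\ref{lem:rank}(2), \emph{the anchors of a given $Z\in\Omega_Y$ are separated by only finitely many members of $\Omega_Y$.} All other crossings are handled by the following lemma. Its assertion about stabilisers is a version of Kropholler's observation \cite{Kro}; the new point is the drop in complexity.

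\begin{lem}[Corner Lemma]\label{lem:corner}
Let $Y\in\mathcal B$ be a cut. Suppose $Z,Z'\in\Omega_Y$ cross and $Z'$ does not separate the anchors of $Z$. Then some corner $J$ of $Z$ and $Z'$ is a cut with $c(J)<c(Y)$, and $G_Z\cap G_{Z'}$ has finite index in $G_J$.
\end{lem}
\begin{proof}
Replacing $Z'$ by its complement if necessary, assume $\hat Z'$ contains no anchor of $Z$. Choose a top edge $(q,q')$ of $Z'$. Replacing $Z$ by its complement if necessary, assume $q\notin\hat Z$. Put $J=Z\cap Z'$ and $c(Y)=(k,m)$.

Every element of $\hat\delta J$ starts in $\hat Z\cap\hat Z'$ and lies in $\hat\delta Z\cup\hat\delta Z'$. If it also lies in $\hat E^{(k)}$, it is a top edge of $Z$ or $Z'$. It is not a top edge of $Z$, since those start outside $\hat Z'$, and it is not $(q,q')$. So $\hat\delta J$ has at most $m-1$ elements in $\hat E^{(k)}$ and none in $\hat E^{(k+1)}$. This gives the inequality, once we know that $J$ is a cut.

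Fix $(x,y)\in E$. We show that there are finitely many pairs $(gZ,gZ')$ with $(x,y)\in\delta(gJ)$. For such a pair, $x\in gZ\cap gZ'$, and one of $gZ,gZ'$ separates $x$ from $y$. If $gZ$ does, there are finitely many choices for it by (C1). For each choice, $gZ'$ separates $x$ from the anchors of $gZ$, which leaves finitely many choices for $gZ'$ by Lemma~\ref{lem:rank}(2). If instead $gZ'$ does, there are finitely many choices for it, and $gZ$ separates $x$ from $gq$, which is one of the finitely many anchors of $gZ'$. Again there are finitely many pairs.

Thus $\{g:(x,y)\in\delta(gJ)\}$ is a finite union of left cosets of $G_Z\cap G_{Z'}$. This proves (C1) for $J$. Taking $(x,y)\in\delta J$ shows that $G_Z\cap G_{Z'}$ has finite index in $G_J$, and (C2) follows.
\end{proof}

\subsection{Resolving a Cut}
A $G$-tree is \emph{adapted} to a cut $Y\subseteq G/H$ if $H$ is elliptic and each edge stabiliser is virtually contained in a conjugate of $G_Y$. It \emph{resolves} $Y$ if, in addition, each vertex stabiliser has $d_Y$-bounded orbits in $G/H$.

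\begin{thm}\label{thm:resolve}
Let $G$ be finitely generated and $H\leq G$. Every cut $A\subseteq G/H$ is resolved by some $G$-tree.
\end{thm}
\begin{proof}
We use the standard refinement of trees \cite{GL}. Let $\T$ be a $G$-tree in which $H$ is elliptic, and choose orbit representatives of its vertices, one of them fixed by $H$. For each representative $t$, suppose we have a $G_t$-tree $\T_t$ in which the stabilisers of edges at $t$ are elliptic, as is $H$ if $H\leq G_t$. Replacing each $t$ equivariantly by $\T_t$ gives a $G$-tree in which $H$ is elliptic. Up to conjugacy, its vertex stabilisers are those of the $\T_t$, and its edge stabilisers are those of $\T$ and of the $\T_t$.

We prove by induction on complexity that every cut $Y\in\mathcal B$ is resolved.

\emph{Step 1: the corners.} By Lemma~\ref{lem:orbits}, the corners that Lemma~\ref{lem:corner} supplies for $\Omega_Y$ lie in the orbits of finitely many cuts $J_1,\dots,J_r\in\mathcal B$, possibly none. By induction, each $J_i$ is resolved by a tree $\T_i$. This tree is adapted to $Y$, since $G_{J_i}$ is virtually contained in a conjugate of $G_Y$. An edge stabiliser of any tree adapted to $Y$ is virtually contained in a conjugate of $H$, so it is elliptic in every $\T_i$.

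We can therefore start from a point and refine $r$ times, letting the vertex stabilisers act on $\T_1,\dots,\T_r$ in turn. We obtain a tree $\T$ adapted to $Y$ whose vertex stabilisers have $d_{J_i}$-bounded orbits for all $i$. As $G$ is finitely generated, we may pass to an invariant subtree with finitely many orbits of edges. It remains to refine $\T$ at each representative vertex $t$. Put $L=G_t$.

\emph{Step 2: a cut system for $L$.} Since $G$ is finitely generated, $L$ is generated by a finite set together with the stabilisers of representatives of the finitely many $L$-orbits of edges at $t$ \cite{GL}. Each of these stabilisers virtually fixes a point of $V$. Let $F_0\subseteq V$ consist of one such point for each, together with $o$. Then $L$ is generated by a finite set $S_L$ and the groups $L_x$, $x\in F_0$. Joining all pairs of points of $F_0\cup S_LF_0$, and translating by $L$, makes $U_0=LF_0$ the vertex set of an $L$-graph. It is connected because the stabiliser of the component containing $F_0$ contains all these generators.

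Let $\Omega_1$ be the set of members of $\Omega_Y$ that separate $U_0$. Each separates the endpoints of an edge of this graph, so $\Omega_1$ is a finite union of $L$-orbits. For each orbit representative $Z$, add to $F_0$ a point of $V$ with finite $G_Z$-orbit, and join it to $o$. Translating by $L$ gives an $L$-graph with vertex set $U\supseteq U_0$.

Put $\Omega=\{Z\cap U:Z\in\Omega_1\}$. By (C1), the map $Z\mapsto Z\cap U$ on $\Omega_1$ has finite fibres, and they have bounded size because there are finitely many orbits. So $L\cap G_Z$ has finite index in $L_{Z\cap U}$, and $\Omega$ is a cut system. On $U_0$, the pseudometrics $d_\Omega$ and $d_Y$ agree up to a multiplicative constant. For both of them, $U$ is within bounded distance of $U_0$. Hence they have the same bounded subsets of $U$.

\emph{Step 3: deep crossings.} Suppose $Z\cap U$ and $Z'\cap U$ cross deeply. We claim that $Z'$ separates the anchors of $Z$. If not, some corner $J$ of $Z$ and $Z'$ is a translate of a $J_i$, so $L$ has $d_J$-bounded orbits. By Lemma~\ref{lem:bounded}, one of $J\cap U$ and $J^*\cap U$ is a finite union of $(L\cap G_J)$-orbits. It is then $d_Y$-bounded, by (C2) for $J$. But both sets contain a corner of $Z\cap U$ and $Z'\cap U$, a contradiction.

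It follows that each member of $\Omega$ crosses only finitely many others deeply. Let $\T_t$ be the $L$-tree given by Proposition~\ref{prop:finite}. By the choice of $F_0$, the stabilisers of edges at $t$ are elliptic in $\T_t$, and so is $L\cap H$. The edge stabilisers of $\T_t$ are virtually contained in conjugates of $G_Y$, and its vertex stabilisers have $d_Y$-bounded orbits. Refining $\T$ by these trees resolves $Y$.
\end{proof}

\kropthm
\begin{proof}[Proof of Theorem~\ref{thm:krop}]
By Lemma~\ref{lem:atoms}, there is an atom $Y\subseteq C$ that is not near $H$. Neither is $Y^*\supseteq C^*$. We have $YH=Y$, and by the same lemma $Y$ is a cut in $G/H$ with $G_Y$ virtually contained in $H$. Let $\T$ resolve $Y$. If $G$ fixed a vertex, Lemma~\ref{lem:bounded} would put $Y$ or $Y^*$ near $G_Y$, and so near $H$. Hence $G$ has no fixed vertex, and it splits over the stabiliser of any edge of the minimal invariant subtree. A suitable translate of this edge has stabiliser virtually contained in $H$.
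\end{proof}

\subsection{A Relative Version}
For two components we shall need to allow some cosets to cross. The following extension is in the spirit of Niblo's singularity obstruction \cite{Nib}.

\begin{thm}\label{thm:relative}
Let $H\leq M\leq G$ with $|G:M|=\infty$, and let $C$ be a proper $H$-almost invariant set. If the cosets $gH$ with $g\notin M$ are uniformly one-sided for $C$, then $G$ splits over a subgroup virtually contained in $M$.
\end{thm}
\begin{proof}
Straighten $C$. Each coset $gH$ with $g\notin M$ then lies in a single atom. Replacing $C$ by an atom $Y$ as in Lemma~\ref{lem:atoms}(2), and $H$ by $H_Y$, we may assume that $HC=C$ and that each such coset lies in $C$ or $C^*$.

For $v\notin M$, let $X_v$ be the side of $C$ that misses $vH$, and $X'_v$ the side of $vC$ that misses $H$. Put $J_v=X_v\cap X_v'$ and $K_v=H\cap vHv^{-1}$. For each $\rho$ there is a $\rho'$, independent of $v$, such that
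\begin{equation}\label{eq:corner}
\bigl(N_\rho(X_v)\cap N_\rho(X'_v)\bigr)\setminus J_v\subseteq N_{\rho'}(H)\cap N_{\rho'}(vH).
\end{equation}
Indeed, a point on the left that is outside $X_v$ is close to both sides of $C$, hence to $H$. It is then close to both sides of $vC$, hence to $vH$. The other case is symmetric.

The right side of \eqref{eq:corner} is near $K_v$ by Lemma~\ref{lem:basic}(3). Taking $\rho=1$ shows that $J_v$ is $K_v$-almost invariant. It also shows that $J_v$ is empty unless $d(H,vH)\leq2\rho'$, which confines $v$ to finitely many double cosets of $H$.

\emph{Case 1: some $J_v$ is not near $K_v$.} Then $J_v$ is proper, since $J_v^*\supseteq X_v^*$. For any $g\in G$, one of $g$ and $gv$ is outside $M$, while $gK_v\subseteq gH$ and $gK_vv\subseteq gvH$. So $gK_v$ lies within $|v|$ of one side of $C$. Applying this to $v^{-1}g$, it also lies within $|v|$ of one side of $vC$. Hence it lies in $N_{|v|}(J_v^*)$ or in $N_{|v|}(X_v)\cap N_{|v|}(X_v')$. By Lemma~\ref{lem:basic}(1) and \eqref{eq:corner}, the cosets of $K_v$ are uniformly one-sided for $J_v$. Straighten $J_v$ and apply Theorem~\ref{thm:krop}.

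\emph{Case 2: every $J_v$ is near $K_v$.} Since $J_{hvh'}=hJ_v$ for $h,h'\in H$, all the $J_v$ lie in a single $N_R(H)$. Let $Q$ be the set of $g\in M$ such that no $vC$ with $v\notin M$ separates $1$ from $g$. This family of translates is $M$-invariant, so $Q$ is a subgroup, and $H\leq Q\leq M$. By Lemma~\ref{lem:basic}(2), $C$ is a proper $Q$-almost invariant set.

If $g\notin M$, then $g^{-1}C$ does not separate $Q$, so $gQ$ lies in $C$ or $C^*$. If $g\in M\setminus Q$, then some $vC$ with $v\notin M$ separates $1$ from $g$ and does not separate $gQ$. In this case $gQ\subseteq X_v'\subseteq X_v^*\cup N_R(H)$. So the cosets of $Q$ are uniformly one-sided for $C$. Straighten $C$ and apply Theorem~\ref{thm:krop} to $Q$.
\end{proof}

\section{Constructing a Splitting}\label{sec:split}

In this section $W\subseteq G$ is a coarse $PD_n$ subspace and $C$ is a coarse complementary component of $W$.

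\subsection{Essential Components}

\begin{defn}
We call $C$ \emph{essential} if $HX_n(W)\to HX_n(W\cup C)$ is zero. Equivalently, there is an $(n+1)$-chain supported in some $C\cup N_R(W)$ whose boundary is near $W$ and has degree one.
\end{defn}

This property passes to larger components, is unaffected by changes near $W$, and is preserved by quasi-isometries.

\begin{rem}
For $G$ of type $FP_{n+1}$, Margolis asks instead that the restriction map $H^n_{\mathrm{coarse}}(W\cup C)\to H^n_{\mathrm{coarse}}(W)$ be zero. The definitions agree. Indeed, $W\cup C$ then carries a uniformly $n$-acyclic metric complex \cite[\S\S3, 5]{Mar18}, and the comparison in the proof of Lemma~\ref{lem:degree} identifies our map with the linear dual of his.
\end{rem}

For a chain $z$ and a set $X$, let $z|_X$ be the sum of the simplices of $z$ whose first vertex is in $X$. If $z$ has scale $r$, then
\begin{equation}\label{eq:restrict}
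\partial(z|_X)+(\partial z)|_X\quad\text{is supported in }N_r(X)\cap N_r(X^*).
\end{equation}

\begin{lem}\label{lem:connected}
If $C$ is essential, then for all large $r$ there is a connected component $D\subseteq C$ of $\Gamma\setminus N_r(W)$ such that $D$ is essential and $W$ is near $D$.
\end{lem}
\begin{proof}
For large $r$, the set $C\setminus N_r(W)$ is a union of connected components $D$ of $\Gamma\setminus N_r(W)$. Let $z$ be a chain showing that $C$ is essential. By \eqref{eq:restrict}, the cycles $y_D=\partial(z|_D)$ all lie in one neighbourhood of $W$. Their sum is locally finite, and differs from $\partial z$ by the boundary of a chain near $W$. So it has degree one. By Lemma~\ref{lem:degree}(1), some $y_D$ has degree one, and this $y_D$ passes uniformly close to every point of $W$. Since $y_D$ is near $D$, the lemma follows.
\end{proof}

\subsection{The Boundary Functional and its Stabilisers}
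If $z$ is an $(n+1)$-cycle in $G$, then $\partial(z|_C)$ is near $W$ by \eqref{eq:restrict}. Define
\[\alpha_C(z)=\deg\partial(z|_C).\]
If $z=z'+z''$, with $z'$ supported in $C\cup N_R(W)$ and $z''$ in $C^*\cup N_R(W)$, then $z|_C+z'$ is near $W$, so $\alpha_C(z)=\deg\partial z'$. Applying this to $\partial w=\partial(w|_C)+\partial(w|_{C^*})$ shows that $\alpha_C$ vanishes on boundaries. It is the Mayer--Vietoris map $HX_{n+1}(G)\to HX_n(W)=\Z_2$.

Suppose $C_1,C_2$ are disjoint and essential, with corresponding chains $z_1,z_2$. Then $\partial z_1+\partial z_2$ bounds a chain $w$ near $W$. The cycle $z_{12}=z_1+z_2+w$ satisfies
\begin{equation}\label{eq:z12}
\operatorname{supp}z_{12}\subseteq C_1\cup C_2\cup N_R(W)\text{ for some }R,\qquad\alpha_{C_1}(z_{12})=\alpha_{C_2}(z_{12})=1.
\end{equation}

As we make no finiteness assumption, we work one scale at a time. Let $\cZ_r$ be the space of $(n+1)$-cycles of scale $r$, and let $T_r(C)\leq G$ be the stabiliser of $\alpha_C|_{\cZ_r}$ under the action $(g\alpha)(z)=\alpha(g^{-1}z)$. These groups decrease as $r$ increases. A functional on $\cZ_r$ is \emph{carried by} a set $B$ if its value on $z$ depends only on the simplices of $z$ contained in $B$. The next two lemmas are our versions of Kleiner's mobility argument and Margolis' non-crossing lemma \cite[\S\S6.1, 6.2]{Mar18}.

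\begin{lem}\label{lem:mobility}
For each $r$, the set $W$ is near $T_r(C)$. Moreover, there is a $\rho$ such that $g\alpha_C|_{\cZ_r}$ is carried by $N_\rho(p)$ for all $g\in G$ and $p\in gT_r(C)$.
\end{lem}
\begin{proof}
Write $\alpha=\alpha_C|_{\cZ_r}$. By \eqref{eq:restrict} and Lemma~\ref{lem:degree}(1), there is a $\rho_0$ such that $\alpha$ is carried by $N_{\rho_0}(x)$ for every $x\in W$. The functionals $x^{-1}\alpha$, $x\in W$, are thus carried by one finite ball, so there are finitely many of them. Hence $W$ lies in finitely many right cosets of $T_r(C)$. Also $\alpha$ is carried by some $N_\rho(1)$, so $g\alpha=p\alpha$ is carried by $N_\rho(p)$.
\end{proof}

\begin{lem}\label{lem:noncrossing}
For each $r$, the following holds for all large $s$. Let $\beta$ be a linear functional on $\cZ_s$ that is carried by $N_\rho(p)$ and also by $N_\rho(q)$, where $p\in C$ and $q\in C^*$ lie outside $N_{\rho+s}(W)$. Then $\beta|_{\cZ_r}$ is either zero or $\alpha_C|_{\cZ_r}$.
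\end{lem}
\begin{proof}
Let $z\in\cZ_r$ with $\alpha_C(z)=0$. By Lemma~\ref{lem:degree}(2), $\partial(z|_C)$ bounds a chain $w$ of scale $s$ in $N_s(W)$, for all large $s$ independently of $z$. Then $z$ is the sum of the cycles $z|_C+w$ and $z|_{C^*}+w$. For large $s$ they lie in $\cZ_s$, the first misses $N_\rho(q)$, and the second misses $N_\rho(p)$. So $\beta(z)=0$. Thus $\beta$ vanishes on the kernel of $\alpha_C|_{\cZ_r}$.
\end{proof}

\subsection{The Main Theorem}

\mainthm
\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1): We may assume the three components $C_1,C_2,C_3$ partition $G$. Write $\alpha_i=\alpha_{C_i}$, and choose $r$ so that the cycles $z_{ij}$ of \eqref{eq:z12} lie in $\cZ_r$. For $\{i,j,k\}=\{1,2,3\}$ we have $\alpha_i(z_{ij})=1$ and $\alpha_k(z_{ij})=0$. So the $\alpha_i|_{\cZ_r}$ are distinct and non-zero. Choose $s\geq r$ so that Lemma~\ref{lem:noncrossing} holds for each $C_i$, and $\rho$ so that Lemma~\ref{lem:mobility} holds at scale $s$ for each $C_i$. Put
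\[H=T_s(C_1)\cap T_s(C_2)\cap T_s(C_3).\]

\emph{The subgroup.} By Lemmas~\ref{lem:mobility} and~\ref{lem:basic}(3), $W$ is near $H$. Conversely, let $h\in H\cap C_k$. The functional $\alpha_i|_{\cZ_s}$ is carried by $N_\rho(h)$, so this ball meets the support of $z_{ij}$, which lies in $C_k^*\cup N_R(W)$. Hence $h$ is uniformly close to $W$. So $H$ and $W$ are at finite Hausdorff distance.

Suppose a coset $gH$ has points outside $N_{\rho+s}(W)$ in both $C_1$ and $C_j$, where $j\neq1$. By Lemmas~\ref{lem:mobility} and~\ref{lem:noncrossing}, the non-zero functional $g\alpha_1|_{\cZ_r}$ equals both $\alpha_1|_{\cZ_r}$ and $\alpha_j|_{\cZ_r}$, which is impossible. So the cosets of $H$ are uniformly one-sided for $C_1$. We now replace $W$ by $H$ and straighten $C_1$, so that $C_1H=C_1$.

\emph{The tree.} For large $R$, no $hC_1$ with $h\in H$ separates a connected component of $\Gamma\setminus N_R(H)$. So by Lemma~\ref{lem:connected}, some atom $Y\subseteq C_1$ is essential. Its complement is essential too, since it contains $C_1^*$. By Lemma~\ref{lem:atoms}, $Y$ is a cut in $G/H$ and $G_Y$ is virtually contained in $H$. Let $\T$ be a tree resolving $Y$, chosen to have no proper invariant subtree. Let $t$ be a vertex fixed by $H$, and put $L=G_t$.

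\emph{The edge.} By Lemma~\ref{lem:bounded}, there is $Y'\in\{Y,Y^*\}$ such that $L\cap Y'$ is near $H$. By Lemma~\ref{lem:basic}(1), so is $N_R(L)\cap Y'$ for each $R$. For $u\in S$, the geodesic $[gt,gut]$ contains $t$ only if $g^{-1}t\in[t,ut]$. This confines $g$ to finitely many right cosets of $L$, and so to some $N_R(L)$.

Lemma~\ref{lem:connected} now gives a connected set $D\subseteq Y'$ that misses $N_R(L)$, with $H\subseteq N_B(D)$ for some $B$. The set $Dt$ lies in a single component of $\T\setminus\{t\}$. Let $e$ be the edge at $t$ leading into that component. For each $h\in H$ there is $g\in N_B(1)$ with $hg\in D$, and then $h^{-1}e$ is the first edge of $[t,gt]$. So the orbit $He$ is finite, and $H$ is near $G_e$.

On the other hand, $G_e$ is virtually contained in some $xHx^{-1}$, so it is near the coarse $PD_n$ space $xH$. Thus $H$ is near $xH$, and Corollary~\ref{cor:packing} shows that $xH$ is near $H$. Therefore $G_e$ is at finite Hausdorff distance from $H$. Since $\T$ is minimal, $G$ splits over $G_e$.

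(2): We may assume the two components are $C$ and $C^*$. Then $\alpha_C\neq0$ by \eqref{eq:z12}. If $\alpha_C$ is $G$-invariant we are done. Otherwise, write $T_r=T_r(C)$ and choose $r_0$ with $T_{r_0}\neq G$; in particular $\alpha_C|_{\cZ_{r_0}}\neq0$. Choose $r_0\leq r_1\leq r_2$ so that Lemma~\ref{lem:noncrossing} holds with $(r,s)=(r_i,r_{i+1})$ for $i=0,1$.

If $g\notin T_{r_i}$, then $g\alpha_C|_{\cZ_{r_i}}$ is neither zero nor $\alpha_C|_{\cZ_{r_i}}$. By Lemmas~\ref{lem:mobility} and~\ref{lem:noncrossing}, the coset $gT_{r_{i+1}}$ then lies in $C\cup N_R(W)$ or in $C^*\cup N_R(W)$, where $R$ does not depend on $g$.

For $i=0$, this gives a coset of $T_{r_1}$ that misses arbitrarily large balls, so $T_{r_1}$ has infinite index. As $W$ is near $T_{r_2}$, Lemma~\ref{lem:basic}(2) shows that $C$ is a proper $T_{r_2}$-almost invariant set. For $i=1$, we get the remaining hypothesis of Theorem~\ref{thm:relative} with $H=T_{r_2}$ and $M=T_{r_1}$. Hence $G$ splits.
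\end{proof}

\subsection{Applications}
The first part of the next proposition justifies the remark on coarse manifold groups made in the introduction.

\begin{prop}\label{prop:fp}
Suppose $G$ is of type $FP_{n+1}$.
\begin{enumerate}
\item If $\alpha_C$ is non-zero and $G$-invariant, then $H^{n+1}(G,\Z_2G)$ has a non-zero invariant element.
\item If $G$ is $(n-1)$-acyclic at infinity and $C$ and $C^*$ are deep, then both are essential.
\end{enumerate}
\end{prop}
\begin{proof}
Take a free $\Z_2G$-resolution $\sF_\bullet$ of $\Z_2$, with $\sF_0=\Z_2G$, that is finitely generated up to dimension $n+1$. Place the $g$-translate of each free generator at $g$. For $k\leq n+1$, the group $H^k(G,\Z_2G)$ consists of finitely supported cocycles modulo coboundaries of finitely supported cochains. By linear duality, such a cocycle is trivial exactly when it vanishes on all infinite cycles in $\sF_k$. Choose an equivariant homotopy equivalence of resolutions $j:\sF_\bullet\to\Delta_\bullet(G)$. Equivariant maps extend to infinite chains that involve finitely many orbits, so every class in $HX_{n+1}(G)$ is represented by $jz$ for some infinite cycle $z$.

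Let $\chi$ be the projection of $\sF_\bullet$ onto the span of the basis elements placed in $C$, and put $\kappa=\partial\chi+\chi\partial$. Then $\kappa$ commutes with $\partial$, and in dimensions at most $n+1$ it vanishes on basis elements far from $W$. With $f$ as in the proof of Lemma~\ref{lem:degree}, define
\[\theta:\sC_k\to\sF_c^{n+1-k},\qquad\theta(b)=(\bar Pb)\circ f\circ j\circ\kappa\qquad(0\leq k\leq n).\]
This map has finite displacement, and $\delta\theta=\theta\partial$. Let $b\in\sC_0$ be a basis element and $z$ an infinite $(n+1)$-cycle. Then $j\kappa z=\partial j\chi z$, and $j\chi z$ differs from $(jz)|_C$ by a chain near $W$. So \eqref{eq:deg} gives $\theta(b)(z)=\alpha_C(jz)$. Hence the class of $\theta(b)$ is zero exactly when $\alpha_C$ is, and it is invariant if $\alpha_C$ is. This proves (1).

For (2) it suffices to show $\alpha_C\neq0$, because if $\alpha_C(z)=1$ then $z|_C$ and $z|_{C^*}$ show that $C$ and $C^*$ are essential. Suppose $\alpha_C=0$. We construct maps $h:\sC_k\to\sF_c^{n-k}$ of finite displacement, for $0\leq k\leq n$, such that
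\[\delta h(b)=\theta(b)+h(\partial b).\]
By induction, the right side is a cocycle supported uniformly close to the basis element $b$. Its class vanishes: for $k=0$ because $\alpha_C=0$, and for $k>0$ by acyclicity at infinity. Up to translation only finitely many such cocycles occur, so $h(b)$ can be chosen uniformly close to $b$.

Extend these maps to infinite chains, and let $y=P(\mathbf 1)$, where $\mathbf 1$ is the constant $0$-cocycle. Then $\partial y=0$ and $\bar Py=\mathbf 1$. Therefore $\delta h(y)=\theta(y)=\delta\mathbf 1_C$, so $\mathbf 1_C+h(y)$ is a constant function on $G$. As $h(y)$ is supported near $W$, either $C$ or $C^*$ is near $W$, a contradiction.
\end{proof}

\acycthm
\begin{proof}[Proof of Theorem~\ref{thm:acyc}]
By Proposition~\ref{prop:fp}(2), the given deep components are essential. The last assertion is then Theorem~\ref{thm:main}(1). If $G$ does not split, the proof of Theorem~\ref{thm:main}(2) and Proposition~\ref{prop:fp}(1) give a non-zero invariant element of $H^{n+1}(G,\Z_2G)$. This space has countable dimension, since $G$ is of type $FP_{n+1}$. We conclude by \cite[Theorem A]{Mar24}: if $H^k(G,\Z_2G)=0$ for $k<m$, and $H^m(G,\Z_2G)$ has countable dimension and a non-zero finite dimensional invariant subspace, then $G$ is a coarse $PD_m$ group.
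\end{proof}

\commcor
\begin{proof}[Proof of Corollary~\ref{cor:comm}]
By Theorem~\ref{thm:main}(1), it suffices to find three disjoint essential components of $H$. As in \cite[\S6.4]{Mar18}, we use rays of commensurable edge groups. Let $C$ be the set of $g$ such that $gv$ is on the same side of $e$ as $v$. This set is $H$-almost invariant. Choose $a\in\mathrm{Comm}_{G_v}(H)\setminus H$, and $b,b'\in\mathrm{Comm}_{G_w}(H)$ with $e,be,b'e$ distinct. The cosets $aH,bH,b'H$ are at finite Hausdorff distance from $H$. So $C,bC,b'C$ are disjoint coarse complementary components of $H$, and it is enough to show that $C$ is essential.

Let $y$ be a cycle of degree one in $H$. For $u\in\{a,b\}$, the cycle $uy$ also has degree one, so $y+uy=\partial w_u$ with $w_u$ near $H$. Let $g_0,g_1,g_2,\dots$ be the sequence $1,a,ab,aba,\dots$, and put $u_i=g_i^{-1}g_{i+1}$. The edges $g_ie$ form a ray, so the cosets $g_iH$ are distinct, and they lie in $C$. Hence $\sum_ig_iw_{u_i}$ is a locally finite sum. It is a chain supported in some $C\cup N_R(H)$, and its boundary is $y$.
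\end{proof}

\subsection{Examples}\label{sec:examples}
The Euclidean reflection group of type $\tilde A_m$ does not split when $m\geq2$, since any two of its standard generators generate a finite group \cite{Ser}. Let $W$ be a subset at finite Hausdorff distance from an affine $n$-plane. Taking $m=n+1$ shows that the second alternative in Theorem~\ref{thm:main}(2) is needed. Taking $m=n+2$ shows that one essential component is not enough. The remaining examples use the following lemma.

\begin{lem}\label{lem:fa}
Let $\Pi$ be a graph product of finite cyclic groups over a finite graph, and let $\Sigma$ be a finite group of symmetries of the labelled graph. Suppose that each $\Sigma$-orbit of vertices spans a connected subgraph, and any two orbits are joined by an edge. Then every action of $\Pi\rtimes\Sigma$ on a tree has a fixed vertex.
\end{lem}
\begin{proof}
Let $F_v$ be the fixed subtree of the vertex group at $v$. If $u$ and $v$ are adjacent, then $F_u$ meets $F_v$. Choose a vertex $p$ fixed by $\Sigma$ that minimises $\sum_vd(p,F_v)$, and suppose the sum is positive. The vertices $v$ with $p\notin F_v$ span a connected $\Sigma$-invariant subgraph. So their subtrees all lie beyond a single $\Sigma$-invariant edge $e$ at $p$. Every other vertex $u$ is adjacent to one of them, so $F_u$ contains $e$. Moving $p$ across $e$ decreases the sum, a contradiction.
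\end{proof}

\begin{exmp}[Deep components are not enough]
Let $\Pi$ be the right-angled Coxeter group on the square grid graph with vertex set $\Z_5^2$, and let $G=\Pi\rtimes\Z_5^2$, with $\Z_5^2$ acting by translations. By Lemma~\ref{lem:fa}, $G$ does not split.

The eight vertices surrounding a vertex $v$ span an $8$-cycle, so they generate a virtual surface group $W$. The four neighbours of $v$ generate an infinite index subgroup $K\leq W$. Let $D\subseteq\Pi$ be the half-space of elements with a reduced word beginning with $v$. It is a deep coarse complementary component of $K$. Its translates $wD$, for $wK\in W/K$, are disjoint coarse complementary components of $W$, and they are deep by Lemma~\ref{lem:basic}(2). So the coarse $PD_2$ subgroup $W$ coarsely $k$-separates $\Pi$, and hence $G$, for every $k$.
\end{exmp}

\begin{exmp}[Two components do not give a coarse $PD_n$ edge group]
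Let $\Lambda$ be the flag complex with vertices $a_i,t_{ij},b_j$, for $i,j\in\Z_5$, and edges
\[t_{ij}\sim t_{i+1,j},\,t_{i,j+1},\,t_{i+1,j+1};\qquad a_i\sim a_{i+1},\,t_{ij},\,t_{i+1,j};\qquad b_j\sim b_{j+1},\,t_{ij},\,t_{i,j+1}.\]
The $t_{ij}$ span a torus. Together with the $a_i$ they span a solid torus whose meridians have $i$ constant, and together with the $b_j$ one whose meridians have $j$ constant. So $\Lambda$ is a $3$-sphere. Let $\Pi$ be the graph product with $\Z_3$ at each $b_j$ and $\Z_2$ elsewhere, and let $G=\Pi\rtimes\Z_5^2$, with $\Z_5^2$ translating the indices.

A graph product of finite groups acts geometrically on a right-angled building. By \cite{DDJMO}, its cohomology with integral group ring coefficients in dimension $k$ is a direct sum of copies of the groups $\tilde H^{k-1}(\Lambda-\sigma)$. Here $\Lambda$ is the defining flag complex, $\sigma$ ranges over its simplices, and the term $\sigma=\emptyset$ always occurs. In our case these groups are free and vanish for $k\neq4$, so $G$ is $2$-acyclic at infinity. An apartment of the building is a coarse $PD_4$ subspace that is not coarsely dense, so $G$ is not a coarse $PD_4$ group by Corollary~\ref{cor:packing}. The link of $a_0$ is a $2$-sphere containing no $b_j$. It generates a coarse $PD_3$ subgroup over which $\Pi$ splits, and which therefore coarsely separates $G$. Thus Theorem~\ref{thm:acyc} applies with $n=3$.

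However, $G$ does not split over any coarse $PD_3$ subgroup. Write $G=G_a*_KG_b$, where $K$ is generated by $\Z_5^2$ and the $t_{ij}$, and $G_a$ and $G_b$ are obtained by adjoining the $a_i$ and the $b_j$ respectively. By Lemma~\ref{lem:fa}, both $G_a$ and $G_b$ are elliptic in every splitting of $G$, so every edge group contains a conjugate of $K$. The formula above, applied to the torus, shows that $H^k(K,\Z_2K)\neq0$ for $k=2,3$. So $HX_3(K)\neq0$, while $K$ is not a coarse $PD_3$ group. By Corollary~\ref{cor:packing}, no coarse $PD_3$ subgroup contains $K$.
\end{exmp}

\end{document}
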